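\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\interior}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Kd}{\mathcal{K}^d}
\newcommand{\KD}{\mathcal{K}_D}
\newcommand{\RD}{\mathcal{R}_D}
\newcommand{\Lpm}{\mathsf{L}^{\pm}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dint}{\,\mathrm{d}}
\newcommand{\lo}{\underline{c}}
\newcommand{\up}{\overline{c}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}
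\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Generalized RS-movements, mixed volumes and Sylvester's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sylvester's problem, convex position, shadow system, mixed volume, decomposability}

\begin{document}

\begin{abstract}
We consider the probability that $n$ independent uniform random points of a convex body in $\R^d$ are in convex position. Our main result states that ellipsoids maximize this probability for all $d\geq 2$ and $n\geq d+2$, and that there are no other local maximizers. The proof proceeds by means of a representation of the probability in terms of mixed volumes. It also shows that ellipsoids maximize all moments of the number of vertices of a random polytope, as well as the expected number of empty convex polytopes in a random sample. For bodies with a flat floor, we prove that local minimizers are indecomposable, and hence triangles in the planar case.
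\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sect_introduction}

For $d\geq 2$, let $\Kd$ be the space of convex bodies in $\R^d$ with non-empty interior, equipped with the Hausdorff metric. Given $K\in\Kd$, let $X_1,X_2,\dots$ be independent random points, uniformly distributed in $K$. The \emph{probability of convex position} is
\[
 p_n(K)\coloneqq\mathbb{P}\bigl(X_1,\dots,X_n\text{ are all vertices of }\conv\{X_1,\dots,X_n\}\bigr).
\]
This quantity is affinely invariant and continuous in $K$. It equals $1$ for $n\leq d+1$, so only the case $n\geq d+2$ is of interest.

\emph{Sylvester's problem}, which goes back to the 1860's, asks for the extremizers of $K\mapsto p_n(K)$. In its original form, it concerns four points in the plane, and in this form it was solved in 1917 by Blaschke \cite{bla17}: triangles give the minimum and ellipses give the maximum. For general $n$, the value of $p_n$ was computed by Valtr for parallelograms and triangles \cite{val95,val96} and by Marckert for the disk \cite{mar17}. B\'ar\'any determined the limit of $n^2p_n(K)^{1/n}$ for every planar convex body \cite{bar99} and the order of magnitude of $p_n(K)^{1/n}$ in every dimension \cite{bar01}. The expected answer to Sylvester's problem is that
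\begin{equation}\label{eq_conjecture}
 p_n(\Delta_d)\leq p_n(K)\leq p_n(B^d)\qquad\text{for all }K\in\Kd\text{ and }n\geq d+2,
\end{equation}
where $\Delta_d$ is a simplex and $B^d$ is the Euclidean ball. For $d=2$, this conjecture is stated by Marckert and Rahmani \cite{mr21}. To our knowledge, the following theorem, which combines results from \cite{bla17,gro73,mr21}, lists all pairs $(d,n)$ for which one of the two inequalities has been established.

\begin{theorem}[Blaschke, Groemer, Marckert-Rahmani]\label{thm_known}
The upper bound in \eqref{eq_conjecture} holds if $n=d+2$ or $(d,n)=(2,5)$. The lower bound holds if $d=2$ and $n\in\{4,5\}$.
\end{theorem}

The case $n=d+2$ is special because, almost surely, at most one point fails to be a vertex. Therefore,
\begin{equation}\label{eq_simplex}
 p_{d+2}(K)=1-(d+2)\,\frac{\E\vol(\conv\{X_1,\dots,X_{d+1}\})}{\vol(K)},
\end{equation}
and the volume of a simplex is a convex function along shadow systems. For larger $n$, this convexity is no longer available. If we fix the projections of the points onto a hyperplane, then the heights that put the points in convex position form a union of polytopes, whose number can be exponential in $n$. The Brunn-Minkowski inequality controls each of these polytopes, but it says nothing about the sum of their volumes.

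Our approach has a parallel in Kipp's work on local maximizers of the isotropic constant \cite{kip24}. We write points of $\R^d$ as $(x,y)\in\R^{d-1}\times\R$. For a convex body $D\subset\R^{d-1}$ with non-empty interior, let $\KD$ be the set of all $K\in\Kd$ whose projection onto $\R^{d-1}$ is $D$. Each such body has the form
\[
 K=\{(x,y)\mid x\in D,\ a_K(x)\leq y\leq b_K(x)\}
\]
with $a_K$ convex and $b_K$ concave. The map $K\mapsto(a_K,b_K)$ identifies $\KD$ with a convex subset of a function space, and the line segments in this set are the variations that we use.

\begin{definition}\label{def_movement}
A family $(K_t)$ in $\KD$, indexed by an interval containing $0$, is called a \emph{generalized RS-movement} if there are \emph{speed functions} $\beta^-,\beta^+\colon D\to\R$ with
\[
 a_{K_t}=a_{K_0}+t\beta^-\qquad\text{and}\qquad b_{K_t}=b_{K_0}+t\beta^+ .
\]
It is called an \emph{RS-movement} if $\beta^-=\beta^+$.
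\end{definition}

RS-movements are due to Campi, Colesanti and Gronchi \cite{ccg99}. The generalization, in which the two ends of a chord move independently, was introduced in \cite{kip24}; the definition given there contains a further condition that we do not need. Kipp's key observation is that the second derivative of the isotropic constant along such linear variations has a sign as soon as finitely many first derivatives vanish. If a body admits many variations, then these linear conditions can be met, and the body is not a local maximizer. We will show that Sylvester's problem follows the same pattern:
\begin{quotation}
Once the projections of the points are fixed, the second derivative of the probability of convex position along a generalized RS-movement has a sign as soon as a \emph{single} first derivative vanishes.
\end{quotation}
The new ingredient is to let the two ends of a chord vary independently not only for $K$, but also for its convex subsets. The endpoints of the chords of these subsets fill out a single convex body in a space of higher dimension. All of the polytopes mentioned above are coordinate projections of this body, and the sum of their volumes turns out to be a mixed volume. This representation is derived in Section \ref{sect_movements}, after some preparation in Section \ref{sect_mixed_volumes}.

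In Section \ref{sect_maximizers}, we deduce our main result, which settles the upper bound in \eqref{eq_conjecture}.

\begin{theorem}\label{thm_main}
Let $d\geq2$ and $n\geq d+2$. Then every $K\in\Kd$ satisfies
\[
 p_n(K)\leq p_n(B^d),
\]
with equality if and only if $K$ is an ellipsoid. Moreover, every local maximizer of $K\mapsto p_n(K)$ is an ellipsoid.
\end{theorem}

The inequality holds for a larger family of events. For integers $0\leq k\leq m\leq n$ with $m\geq d+1$, let $p_{k,m,n}(K)$ be the probability that
\begin{equation}\label{eq_event}
\begin{gathered}
 X_1,\dots,X_k\text{ are vertices of }P\coloneqq\conv\{X_1,\dots,X_m\},\\
 \text{and none of }X_{m+1},\dots,X_n\text{ belongs to }P.
\end{gathered}
\end{equation}
In particular, $p_{n,n,n}=p_n$.

\begin{theorem}\label{thm_general}
For all $k,m,n$ as above and all $K\in\Kd$, we have
\[
 p_{k,m,n}(K)\leq p_{k,m,n}(B^d).
\]
\end{theorem}

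By Efron's identity \cite{efr65}, the case $k=1$, $m=n$ is Groemer's inequality for the expected volume of a random polytope \cite{gro74}. The cases $k\geq2$, $m=n$ govern the higher moments of the number of vertices. The case $k=m$ concerns \emph{$m$-holes}, that is, sets of $m$ sample points in convex position whose convex hull contains no other sample point; see \cite{bsv23} for the asymptotic theory.

\begin{corollary}\label{cor_moments}
Let $n\geq m\geq d+1$. Among all $K\in\Kd$, ellipsoids maximize every moment of positive integer order of the number of vertices of $\conv\{X_1,\dots,X_n\}$. They also maximize the expected number of $m$-holes in $\{X_1,\dots,X_n\}$.
\end{corollary}

In Section \ref{sect_floor}, we turn to minimizers in the flat floor model of Marckert and Morin \cite{mm24}. Let $\RD$ be the convex cone of non-negative concave functions on $\interior D$. For $b\in\RD\setminus\{0\}$, let $K_b$ be the closure of $\{(x,y)\mid 0\leq y\leq b(x)\}$. We write $q_n(b)$ for the probability that $n$ independent uniform points of $K_b$ are all extreme points of their convex hull with the floor $D\times\{0\}$. As in \cite{kip24}, the decomposability of $b$ is measured by the dimension of the vector space
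\[
 \Lpm(b)\coloneqq\{\beta\colon\interior D\to\R\mid b+\varepsilon\beta,\ b-\varepsilon\beta\in\RD\text{ for some }\varepsilon>0\},
\]
which always contains $b$. Marckert and Morin showed that $q_2$ is minimized by cones over the floor. For arbitrary $n$, we obtain the following counterpart of the main theorem of \cite{kip24}.

\begin{theorem}\label{thm_floor}
Let $n\geq2$. If $b$ is a local minimizer of $q_n$ with respect to the supremum norm, then $\dim\Lpm(b)=1$. For $d=2$, we have
\[
 q_n(b)\geq\frac{2^n}{n!\,(n+1)!}\qquad\text{for all }b\in\RD\setminus\{0\},
\]
with equality if and only if $K_b$ is a triangle.
\end{theorem}

We do not prove the lower bound in \eqref{eq_conjecture}. The obstacle is described in Section \ref{sect_concluding}.

\section{Variations of mixed volumes}\label{sect_mixed_volumes}

The purpose of this section is to record two facts on how mixed volumes vary. The sets that occur are non-empty compact convex subsets of $\R^N$, possibly of lower dimension. We write $[N]\coloneqq\{1,\dots,N\}$, and $C[n]$ stands for $n$ copies of $C$.

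The mixed volume $V$ of $N$ such sets is symmetric, monotone under inclusion and Minkowski linear in each argument \cite[Sect.~5.1]{sch14}. It vanishes if the same segment occurs twice among its arguments. If $S\subset[N]$ has $n$ elements and $C|S$ denotes the projection of $C$ onto the coordinates in $S$, then
\begin{equation}\label{eq_projection}
 V\bigl(C[n],([0,e_j])_{j\notin S}\bigr)=\frac{n!}{N!}\vol_n(C|S),
\end{equation}
see \cite[Thm.~5.3.1]{sch14}. The only deep result that we use is the following consequence of the Alexandrov-Fenchel inequality \cite[Thm.~7.4.5]{sch14}.

\begin{theorem}[General Brunn-Minkowski theorem]\label{thm_bm}
Let $2\leq n\leq N$, and let $\mathcal{D}$ be a tuple of $N-n$ compact convex sets in $\R^N$. For any two compact convex sets $C_0$ and $C_1$, the function
\[
 \lambda\mapsto V\bigl(((1-\lambda)C_0+\lambda C_1)[n],\mathcal{D}\bigr)^{1/n}
\]
is concave on $[0,1]$.
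\end{theorem}

\begin{definition}
A family $(C_t)_{t\in T}$ of compact convex sets, indexed by a convex subset $T$ of a vector space, is called \emph{concave} if
\[
 C_{(1-\lambda)t+\lambda t'}\supset(1-\lambda)C_t+\lambda C_{t'}\qquad\text{for all }t,t'\in T\text{ and }\lambda\in[0,1].
\]
\end{definition}

\begin{proposition}\label{prop_concave}
Let $n$ and $\mathcal{D}$ be as in Theorem \ref{thm_bm}, let $(C_t)_{t\in T}$ be a concave family, and let $M$ be a compact convex set. Then
\[
 (t,s)\mapsto V\bigl((C_t+sM)[n],\mathcal{D}\bigr)^{1/n}
\]
is concave on $T\times[0,\infty)$.
\end{proposition}

\begin{proof}
The family $(t,s)\mapsto C_t+sM$ is again concave. The claim therefore follows from the monotonicity of $V$ and Theorem \ref{thm_bm}.
\end{proof}

The next lemma will allow us to pass from $n$ points to $n-1$ points when we study equality cases. It is a non-smooth form of the fact that a semidefinite Hessian with a zero on its diagonal has zeros in the whole corresponding row. The same fact underlies the classical analysis of equality in the Alexandrov-Fenchel inequality \cite[Sect.~7.4]{sch14}.

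\begin{lemma}\label{lemma_descent}
Let $T\subset\R$ be an open interval and let $\psi\colon T\times[0,\infty)\to\R$ be concave. Assume that $\psi(t,0)$ does not depend on $t$ and that the right derivative $\chi(t)\coloneqq\partial_s\psi(t,0)$ is finite for all $t\in T$. Then $\chi$ is constant.
\end{lemma}

\begin{proof}
Let $c$ be the value of $\psi(\cdot,0)$ and let $t,t'\in T$. Since $T$ is open, we can write $t=(1-\lambda)t''+\lambda t'$ with $t''\in T$ and $\lambda\in(0,1)$. For $s>0$, concavity gives
\[
 \psi(t,\lambda s)-c\geq\lambda\bigl(\psi(t',s)-c\bigr).
\]
Dividing by $\lambda s$ and letting $s\to0$, we obtain $\chi(t)\geq\chi(t')$. The roles of $t$ and $t'$ can be exchanged.
\end{proof}

\section{Generalized RS-movements and convex position}\label{sect_movements}

In this section, we express the probability of the event \eqref{eq_event} through mixed volumes. We fix the integers $k,m,n$ and the set $D$. For $K\in\KD$ and $\bx=(x_1,\dots,x_n)\in D^n$, let $F_\bx(K)$ be the $n$-dimensional volume of the set of all
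\[
 y\in\prod_{i=1}^n[a_K(x_i),b_K(x_i)]
\]
for which the points $X_i=(x_i,y_i)$ satisfy \eqref{eq_event}. By Fubini's theorem,
\begin{equation}\label{eq_fubini}
 p_{k,m,n}(K)=\frac{1}{\vol(K)^n}\int_{D^n}F_\bx(K)\dint\bx .
\end{equation}

We call $\bx$ \emph{generic} if all $x_i$ lie in $\interior D$ and any $d$ of them are affinely independent. Almost every $\bx$ has this property. For generic $\bx$, the polytope
\[
 Q\coloneqq\conv\{x_1,\dots,x_m\}
\]
has non-empty interior in $\R^{d-1}$, and the only points $x_i$ on its boundary are its vertices. We partition $[n]$ into the sets
\[
 I\coloneqq\{i\leq k\mid x_i\in\interior Q\},\qquad
 J\coloneqq\{i>m\mid x_i\in\interior Q\},\qquad
 R\coloneqq[n]\setminus(I\cup J).
\]
The event \eqref{eq_event} puts no restriction on the points with index in $R$. Indeed, if $i\leq k$ and $x_i$ is a vertex of $Q$, then $(x_i,y_i)$ is a vertex of $P$, and if $i>m$ and $x_i\notin Q$, then $(x_i,y_i)\notin P$. A point with index in $A\coloneqq I\cup J$ can fulfill its condition in two ways, on the upper or on the lower side of $P$. We provide one coordinate for each of the two possibilities.

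\begin{construction}\label{constr_body}
Let $\bx$ be generic and $K\in\KD$. We put $N\coloneqq n+|A|$ and write the elements of $\R^N=\R^R\times\R^A\times\R^A$ as $(z,z^+,z^-)$. Let $C_\bx(K)$ be the set of all $(z,z^+,z^-)$ for which there exist a convex function $\lo$ and a concave function $\up$ on $Q$ such that
\[
 a_K\leq\lo\leq\up\leq b_K\quad\text{on }Q
\]
and the following conditions hold:
\begin{enumerate}[label=(\roman*)]
 \item $z_i^-=\lo(x_i)$ and $z_i^+=\up(x_i)$ for $i\in I$,
 \item $a_K(x_i)\leq z_i^-\leq\lo(x_i)$ and $\up(x_i)\leq z_i^+\leq b_K(x_i)$ for $i\in J$,
 \item $\lo(x_i)\leq z_i\leq\up(x_i)$ for $i\in R$ with $i\leq m$,
 \item $a_K(x_i)\leq z_i\leq b_K(x_i)$ for $i\in R$ with $i>m$.
\end{enumerate}
\end{construction}

In the case of convex position, that is, for $k=m=n$, only (i) and (iii) occur.

\begin{lemma}\label{lemma_family}
The set $C_\bx(K)$ is non-empty, compact and convex. If $(K_t)$ is a generalized RS-movement in $\KD$, then the family $t\mapsto C_\bx(K_t)$ is concave.
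\end{lemma}

\begin{proof}
The choice $\lo=a_K$, $\up=b_K$ shows that the set is non-empty, and it is clearly bounded. All conditions in Construction \ref{constr_body} are preserved under taking convex combinations of the data $(z,z^+,z^-,\lo,\up,a_K,b_K)$. This proves the concavity of the family and, applied to a single body $K$, the convexity of $C_\bx(K)$.

For closedness, we note that only the values $\lo_i=\lo(x_i)$ and $\up_i=\up(x_i)$ at the points $x_i\in Q$ enter conditions (i)--(iv). These values satisfy $a_K(x_i)\leq\lo_i\leq\up_i\leq b_K(x_i)$, as well as
\[
 \lo_i\leq\sum_l\lambda_l\lo_l\quad\text{and}\quad\up_i\geq\sum_l\lambda_l\up_l
\]
whenever $x_i=\sum_l\lambda_lx_l$ is a convex combination of such points. Conversely, if numbers $\lo_i,\up_i$ satisfy these inequalities, then the convex hull of the points $(x_i,\lo_i)$ and $(x_i,\up_i)$ is contained in $K$, and its lower and upper boundary functions take the prescribed values. The admissible values thus form a compact set, and the claim follows.
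\end{proof}

For $\sigma\in\{+,-\}^A$, let $\pi_\sigma\colon\R^N\to\R^n$ be the coordinate projection that maps $(z,z^+,z^-)$ to the vector $y$ with
\[
 y_i=z_i\quad\text{for }i\in R\qquad\text{and}\qquad y_i=z_i^{\sigma_i}\quad\text{for }i\in A.
\]
The following lemma is the place where the convexity of $K$ is essential: it guarantees that the coordinates which are projected out impose no additional constraints.

\begin{lemma}\label{lemma_projections}
For generic $\bx$ and $K\in\KD$, we have
\[
 F_\bx(K)=\sum_{\sigma\in\{+,-\}^A}\vol_n\bigl(\pi_\sigma C_\bx(K)\bigr).
\]
\end{lemma}

\begin{proof}
For $y\in\R^n$, let $P_y\coloneqq\conv\{(x_i,y_i)\mid i\leq m\}$, and let $L_y,U_y\colon Q\to\R$ be the lower and upper boundary functions of $P_y$. We claim that $\pi_\sigma C_\bx(K)$ is the set $Y_\sigma$ of all $y$ such that $(x_i,y_i)\in K$ for all $i\in[n]$ and such that every $i\in A$ satisfies
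\begin{equation}\label{eq_pattern}
 y_i\geq U_y(x_i)\quad\text{if }\sigma_i=+,\qquad y_i\leq L_y(x_i)\quad\text{if }\sigma_i=-.
\end{equation}
We note that for $i\in I$, the relevant inequality can only hold with equality, because $(x_i,y_i)\in P_y$.

Let $y=\pi_\sigma(z,z^+,z^-)$ for an element of $C_\bx(K)$ with associated functions $\lo$ and $\up$. Conditions (i)--(iv) show that all points $(x_i,y_i)$ belong to $K$. By (i) and (iii), we have $\lo(x_i)\leq y_i\leq\up(x_i)$ for all $i\leq m$. Since $\lo$ is convex and $\up$ is concave, this implies $\lo\leq L_y\leq U_y\leq\up$. Now \eqref{eq_pattern} follows from (i) and (ii).

Conversely, let $y\in Y_\sigma$. Since $K$ is convex, it contains $P_y$, so we may take $\lo=L_y$ and $\up=U_y$. We put $z_i=y_i$ for $i\in R$ and $z_i^{\sigma_i}=y_i$ for $i\in A$. For $i\in A$, the remaining coordinate is chosen as $z_i^-=L_y(x_i)$ if $\sigma_i=+$, and as $z_i^+=U_y(x_i)$ if $\sigma_i=-$. Then (i)--(iv) hold and $\pi_\sigma(z,z^+,z^-)=y$. This proves the claim.

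Since $\bx$ is generic, the affine dependence of $d+1$ given points $(x_i,y_i)$ amounts to one non-trivial linear equation for $y$. Hence, for almost every $y$, any $d+1$ of these points are affinely independent. For such $y$, the polytope $P_y$ has non-empty interior, so that $L_y<U_y$ on $\interior Q$. Moreover, the only points $(x_i,y_i)$ on the boundary of $P_y$ are its vertices. Consequently, if all points $(x_i,y_i)$ lie in $K$, then they satisfy \eqref{eq_event} if and only if $y\in Y_\sigma$ for some $\sigma$, and this $\sigma$ is unique.
\end{proof}

For $i\in A$, let $e_i^+$ and $e_i^-$ be the standard basis vectors of $\R^N$ that belong to the coordinates $z_i^+$ and $z_i^-$. We consider the squares
\[
 \square_i\coloneqq[0,e_i^+]+[0,e_i^-].
\]
They depend on $\bx$ only through the set $A$, and they do not depend on $K$. We can now prove the central statement of this article.

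\begin{proposition}\label{prop_representation}
For generic $\bx$ and $K\in\KD$, we have
\begin{equation}\label{eq_representation}
 F_\bx(K)=\frac{N!}{n!}\,V\bigl(C_\bx(K)[n],(\square_i)_{i\in A}\bigr).
\end{equation}
In particular, $t\mapsto F_\bx(K_t)^{1/n}$ is concave along every generalized RS-movement in $\KD$.
\end{proposition}

\begin{proof}
By multilinearity, the mixed volume in \eqref{eq_representation} is a sum of $2^{|A|}$ mixed volumes, in each of which every square is replaced by one of its two generating segments. For $\sigma\in\{+,-\}^A$, consider the term that uses the segments $[0,e_i^{-\sigma_i}]$, $i\in A$. By \eqref{eq_projection}, it equals $\frac{n!}{N!}\vol_n(\pi_\sigma C_\bx(K))$. Thus, \eqref{eq_representation} follows from Lemma \ref{lemma_projections}. The second claim follows from Lemma \ref{lemma_family} and Proposition \ref{prop_concave} with $s=0$.
\end{proof}

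\begin{remark}
Wherever $F(t)\coloneqq F_\bx(K_t)$ is positive and twice differentiable, Proposition \ref{prop_representation} says that
\[
 F''\leq\frac{n-1}{n}\,\frac{(F')^2}{F}.
\]
Hence, the single condition $F'=0$ implies $F''\leq0$, as announced in the introduction. It takes the place of the $\frac12(d^2+3d)$ moment conditions in \cite{kip24}.
\end{remark}

\begin{remark}
Fixing the projections and applying a Brunn-type concavity theorem to the heights is a standard device for random polytopes; see the survey \cite{pp17}. The idea of proving log-concavity by recognizing a sum of volumes as a mixed volume is familiar from Stanley's work \cite{sta81}. Sums of volumes of complementary coordinate projections also occur as mixed volumes in the theory of anti-blocking bodies \cite{ass23}.
\end{remark}

\section{Maximizers}\label{sect_maximizers}

In this section, we prove Theorems \ref{thm_main} and \ref{thm_general}. We need a movement for which the first-order condition holds simultaneously for all $\bx$, and such a movement is provided by reflection symmetry.

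\begin{construction}\label{constr_steiner}
Let $K\in\KD$. We put $\ell\coloneqq b_K-a_K$ and $\mu\coloneqq\frac12(a_K+b_K)$. For $t\in[-1,1]$, we define $K_t$ by
\[
 a_{K_t}\coloneqq-\tfrac12\ell+t\mu=\tfrac{1+t}{2}a_K-\tfrac{1-t}{2}b_K,\qquad
 b_{K_t}\coloneqq\tfrac12\ell+t\mu=\tfrac{1+t}{2}b_K-\tfrac{1-t}{2}a_K .
\]
This is an RS-movement, which is continuous in the Hausdorff metric and preserves the volume. We have $K_1=K$, the body $K_0$ is the Steiner symmetral of $K$, and $K_{-t}$ is the reflection of $K_t$ in the hyperplane $\{y=0\}$.
\end{construction}

Since the event \eqref{eq_event} is invariant under reflections, the function $t\mapsto F_\bx(K_t)^{1/n}$ is even. By Proposition \ref{prop_representation}, it is concave for generic $\bx$. It follows that
\begin{equation}\label{eq_monotone}
 t\mapsto F_\bx(K_t)\quad\text{is non-increasing on }[0,1]\text{ for every generic }\bx .
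\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_general}]
By \eqref{eq_fubini} and \eqref{eq_monotone}, Steiner symmetrization in the direction of the last coordinate does not decrease $p_{k,m,n}$. By affine invariance, the same is true for every direction. There is a sequence of iterated Steiner symmetrals of $K$ that converges to a ball \cite[Sect.~10.3]{sch14}. Convergence in $\Kd$ implies convergence of the uniform distributions in total variation, so $p_{k,m,n}$ is continuous, and the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_moments}]
Let $f_0$ be the number of vertices of $\conv\{X_1,\dots,X_n\}$. By exchangeability,
\[
 \E\binom{f_0}{k}=\binom nk\,p_{k,n,n}(K)\qquad\text{for }0\leq k\leq n.
\]
Every power $f_0^r$ is a linear combination of the binomial coefficients $\binom{f_0}{k}$ with non-negative coefficients, which gives the first claim. For the second claim, we note that the expected number of $m$-holes is $\binom nm p_{m,m,n}(K)$.
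\end{proof}

For the rest of this section, we restrict ourselves to convex position. Thus, $F_\bx$ refers to $k=m=n$, where $n$ is the length of the tuple $\bx$. We have $J=\emptyset$, and $A$ consists of the indices $i$ for which $x_i$ is not a vertex of $Q$. To show that \eqref{eq_monotone} becomes strict after integration, we remove the points one at a time.

\begin{lemma}\label{lemma_delete}
Let $(K_t)$ be as in Construction \ref{constr_steiner} and let $0<\tau\leq1$. Let $n\geq d+3$, let $\bx=(\bx',x_n)$ be generic, and assume that $x_n$ lies in the interior of $\conv\{x_1,\dots,x_{n-1}\}$. If $t\mapsto F_\bx(K_t)$ is constant on $(-\tau,\tau)$, then so is $t\mapsto F_{\bx'}(K_t)$.
\end{lemma}

\begin{proof}
We first observe that $F_\bx(K_0)>0$. Indeed, for small $\varepsilon>0$, the points $(x_i,\varepsilon\|x_i\|^2)$ lie in the interior of $K_0$ and are in convex position, and both properties persist under small changes of the heights.

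We have $n\in A$. Let $C_t\coloneqq C_\bx(K_t)$ and
\[
 \psi(t,s)\coloneqq V\bigl((C_t+s[0,e_n^+])[n],(\square_i)_{i\in A}\bigr)^{1/n}.
\]
This function is concave by Lemma \ref{lemma_family} and Proposition \ref{prop_concave}. By \eqref{eq_representation}, $\psi(t,0)$ is equal to a constant $c>0$ on $(-\tau,\tau)$. Expanding the mixed volume in powers of $s$, we get
\[
 \partial_s\psi(t,0)=c^{1-n}\,V\bigl(C_t[n-1],[0,e_n^+],(\square_i)_{i\in A}\bigr),
\]
and Lemma \ref{lemma_descent} shows that this expression is constant on $(-\tau,\tau)$.

We now expand the squares as in the proof of Proposition \ref{prop_representation}. The terms in which $[0,e_n^+]$ occurs twice vanish. In each of the other terms, both $z_n^+$ and $z_n^-$ are projected out. The tuples $\bx$ and $\bx'$ define the same polytope $Q$, so forgetting these two coordinates maps $C_\bx(K_t)$ onto $C_{\bx'}(K_t)$. By \eqref{eq_projection} and Lemma \ref{lemma_projections}, we obtain
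\[
 V\bigl(C_t[n-1],[0,e_n^+],(\square_i)_{i\in A}\bigr)=\frac{(n-1)!}{N!}\,F_{\bx'}(K_t). \qedhere
\]
\end{proof}

\begin{proposition}\label{prop_strict}
Let $(K_t)$ be as in Construction \ref{constr_steiner} and let $n\geq d+2$. If $\mu$ is not affine on $\interior D$, then $t\mapsto p_n(K_t)$ is strictly decreasing on $[0,1]$.
\end{proposition}

\begin{proof}
By \eqref{eq_fubini} and \eqref{eq_monotone}, the function is non-increasing. Suppose that $p_n(K_{\tau'})=p_n(K_\tau)$ for some $0\leq\tau'<\tau\leq1$. Then \eqref{eq_monotone} implies that $F_\bx(K_{\tau'})=F_\bx(K_\tau)$ for almost every $\bx\in D^n$. An even concave function that takes the same value at $\tau'$ and at $\tau$ is constant on $[-\tau,\tau]$. Hence,
\begin{equation}\label{eq_constant}
 t\mapsto F_\bx(K_t)\quad\text{is constant on }(-\tau,\tau)\text{ for almost every }\bx\in D^n .
\end{equation}

Let $n\geq d+3$. By Fubini's theorem, almost every $\bx'\in D^{n-1}$ can be extended by a point $x_n$ in the interior of its convex hull in such a way that $\bx=(\bx',x_n)$ is generic and $F_\bx(K_t)$ is constant on $(-\tau,\tau)$. By Lemma \ref{lemma_delete}, statement \eqref{eq_constant} remains true with $n-1$ in place of $n$. Repeating this step, we find that $p_{d+2}(K_t)$ is constant on $(-\tau,\tau)$.

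The remaining argument is the classical one \cite{gro73,ccg99}. For $d+1$ points $(x_i,y_i)\in K_0$, let
\[
 \delta\coloneqq\det\bigl[(1,x_i,y_i)\bigr]_{i=1}^{d+1}\qquad\text{and}\qquad
 \eta\coloneqq\det\bigl[(1,x_i,\mu(x_i))\bigr]_{i=1}^{d+1}.
\]
By \eqref{eq_simplex}, the integral of $|\delta+t\eta|$ over $K_0^{d+1}$ is constant on $(-\tau,\tau)$. Averaging over $t$ and $-t$, we get
\[
 \int_{K_0^{d+1}}\max\{|\delta|,|t\eta|\}=\int_{K_0^{d+1}}|\delta|\qquad\text{for }|t|<\tau .
\]
Since $\mu$ is continuous on $\interior D$, it follows that $|t\eta|\leq|\delta|$ everywhere on $(\interior K_0)^{d+1}$. Choosing $y_1=\dots=y_{d+1}=0$, we see that $\eta=0$ for all $x_1,\dots,x_{d+1}\in\interior D$. This means that $\mu$ is affine on $\interior D$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The inequality is the case $k=m=n$ of Theorem \ref{thm_general}, and ellipsoids give equality by affine invariance. Assume that $K$ is not an ellipsoid. By Brunn's characterization of ellipsoids \cite[Sect.~10.2]{sch14}, there is a direction for which the midpoints of the chords through $\interior K$ do not lie in a hyperplane. After a rotation, this is the direction of the last coordinate, and $\mu$ is not affine on $\interior D$. Proposition \ref{prop_strict} yields $p_n(K_t)>p_n(K)$ for all $t\in[0,1)$. Since $K_t\to K$ as $t\to1$, the body $K$ is not a local maximizer. In particular, $p_n(K)<p_n(B^d)$.
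\end{proof}

\section{Convex bodies with a flat floor}\label{sect_floor}

In this section, we prove Theorem \ref{thm_floor}. In the presence of a floor, the concavity from Proposition \ref{prop_representation} survives the integration over $\bx$. We can then rule out minimizers by the dimension count from \cite{kip24}.

For $b\in\RD$ and distinct points $x_1,\dots,x_j\in\interior D$, let
\[
 C_{x_1,\dots,x_j}(b)\coloneqq\{(c(x_1),\dots,c(x_j))\mid c\in\RD,\ c\leq b\}\subset\R^j .
\]
A vector $y$ belongs to this set if and only if the points $(x_i,y_i)$ lie in $K_b$ and on the upper boundary of their convex hull with the floor. The height of this convex hull above $x_i$ depends continuously on $y\in[0,\infty)^j$, so the set is compact. It is convex, and $b\mapsto C_{x_1,\dots,x_j}(b)$ is a concave family. If $b\neq0$, then the set has non-empty interior: it contains a neighborhood of the vector with entries $\varepsilon(\rho^2-\|x_i\|^2)$, where $D$ is contained in the open ball of radius $\rho$ around the origin and $\varepsilon>0$ is small.

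Let $\xi_1,\xi_2,\dots$ be independent and uniformly distributed in $D$. We define
\[
 G_0(b)\coloneqq1\qquad\text{and}\qquad G_j(b)\coloneqq\E\vol_j\bigl(C_{\xi_1,\dots,\xi_j}(b)\bigr)\quad\text{for }j\geq1 .
\]
Then $G_1(b)=\E\,b(\xi_1)$ is linear in $b$. For $b\neq0$, we have $G_n(b)>0$ and
\begin{equation}\label{eq_q}
 q_n(b)=\frac{G_n(b)}{G_1(b)^n}.
\end{equation}
The cone over the floor with apex $(x,y)$ has volume $\frac yd\vol_{d-1}(D)$. Two points fail to be extreme if and only if one of them lies in the cone spanned by the other. Therefore,
\begin{equation}\label{eq_G2}
 G_2(b)=G_1(b)^2-\frac1d\,\E\,b(\xi_1)^2 .
\end{equation}

\begin{proposition}\label{prop_floor}
For every $n\geq2$, the function
\[
 \psi_n(b,s)\coloneqq\Biggl(\sum_{j=0}^n\binom nj G_j(b)\,s^{n-j}\Biggr)^{1/n}
\]
is concave on $\RD\times[0,\infty)$.
\end{proposition}

\begin{proof}
Let $N\geq n$, let $B\coloneqq[0,1]^N$, and let $C(b)\coloneqq C_{\xi_1,\dots,\xi_N}(b)$. For $S\subset[N]$, the projection $C(b)|S$ is the set associated with the points $\xi_i$, $i\in S$. Writing $B$ as a sum of $N$ segments and using \eqref{eq_projection}, we get
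\[
 V\bigl(C(b)[j],B[N-j]\bigr)=\binom Nj^{-1}\sum_{|S|=j}\vol_j\bigl(C(b)|S\bigr)\qquad\text{for }1\leq j\leq n .
\]
The right-hand side has expectation $G_j(b)$. Its summands are uniformly bounded, and they are independent for disjoint sets $S$, so its variance is $O(1/N)$. It follows that, for every fixed $(b,s)$,
\[
 V\bigl((C(b)+sB)[n],B[N-n]\bigr)=\sum_{j=0}^n\binom nj V\bigl(C(b)[j],B[N-j]\bigr)\,s^{n-j}
\]
converges in probability to $\psi_n(b,s)^n$ as $N\to\infty$. By Proposition \ref{prop_concave}, the $n$-th root of the left-hand side is almost surely concave in $(b,s)$. Each concavity inequality involves only three pairs $(b,s)$, and hence it passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_floor}]
Let $b$ be a local minimizer and suppose that $\dim\Lpm(b)\geq2$. The elements of $\Lpm(b)$ are bounded, and the linear functional $\beta\mapsto\E\,\beta(\xi_1)$ has a non-trivial kernel on this space. We choose $\beta\neq0$ in this kernel and put $b_t\coloneqq b+t\beta$ for small $|t|$. Then $G_1(b_t)$ is constant. By \eqref{eq_q} and Proposition \ref{prop_floor}, the function $t\mapsto G_n(b_t)^{1/n}$ is concave and has a local minimum at $t=0$. It is therefore constant on an open interval $T$ around $0$.

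If $G_j(b_t)$ is constant on $T$ for some $j\geq3$, then we can apply Lemma \ref{lemma_descent} to $(t,s)\mapsto\psi_j(b_t,s)$. Since
\[
 \partial_s\psi_j(b_t,0)=G_j(b_t)^{1/j-1}\,G_{j-1}(b_t),
\]
the lemma shows that $G_{j-1}(b_t)$ is constant on $T$ as well. By induction, $G_2(b_t)$ is constant on $T$. However, \eqref{eq_G2} gives
\[
 \frac{\mathrm{d}^2}{\mathrm{d}t^2}G_2(b_t)=-\frac2d\,\E\,\beta(\xi_1)^2<0,
\]
because $\beta$ is continuous and non-zero. This contradiction proves the first claim.

Now let $d=2$ and, without loss of generality, $D=[0,1]$. The functions $b\in\RD$ with $G_1(b)=1$ are bounded by $2$, so they form a compact subset of $L^1(D)$. Since $q_n$ is continuous on this set and invariant under scaling, it attains its minimum. Let $b$ be a minimizer. Like every element of $\RD$, it has a unique representation
\[
 b(x)=b(0+)\,(1-x)+b(1-)\,x+\int_{(0,1)}\min\{x(1-r),\,r(1-x)\}\dint\nu(r),
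\]
where $\nu=-b''$ is a non-negative measure. We regard $b(0+)$ and $b(1-)$ as masses at the endpoints of $[0,1]$. If the resulting measure on $[0,1]$ is not concentrated in one point, then splitting it yields a decomposition $b=b_1+b_2$ into two linearly independent elements of $\RD$. Both belong to $\Lpm(b)$, which contradicts the first claim. Hence, the measure is concentrated in one point, and $K_b$ is a triangle. Any two triangles over $D$ are related by an affine map that fixes the floor, so all of them are minimizers. For a triangle, the value of $q_n$ is $2^n/(n!\,(n+1)!)$ by \cite{brsz00}.
\end{proof}

\section{Concluding remarks}\label{sect_concluding}

After Theorem \ref{thm_main}, what remains of \eqref{eq_conjecture} is the lower bound. For $n=d+2$, it is the simplex conjecture for the expected volume of a random simplex. The version with the squared volume is the strong isotropic constant conjecture, for which a proof was recently announced in \cite{oai26}. For $d=2$ and $n\geq6$, our results give some partial information. Let $K$ be a quadrilateral, and choose coordinates in which one of its diagonals is vertical. Then the length and the midpoint of the vertical chords are piecewise affine functions with a break at this diagonal only. Consequently, $K$ is an affine image of $T_t$ for some $t\in[0,1)$, where $T_t$ arises from Construction \ref{constr_steiner} applied to the triangle $T=\{0\leq y\leq\ell(x)\}$. By Proposition \ref{prop_strict},
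\[
 p_n(K)>p_n(\Delta_2)\qquad\text{for every quadrilateral }K\text{ and every }n\geq4 .
\]

For general polygons, one would like to argue as in Section \ref{sect_floor}, since every polygon other than a triangle admits an RS-movement with a non-affine speed function \cite{ccg99}. Proposition \ref{prop_representation} applies to such a movement for each generic $\bx$. The difficulty is that the first-order condition at a minimizer only tells us that the derivative of $F_\bx(K_t)$ vanishes \emph{on average} over $\bx$. In Section \ref{sect_maximizers}, symmetry provided this condition for every $\bx$, and in Section \ref{sect_floor}, the average was itself a limit of mixed volumes. Neither argument applies here, which leaves us with the following question.

\begin{problem}
Let $n\geq6$, and let $(K_t)$ be an RS-movement of planar convex bodies with a non-affine speed function. Can $t\mapsto p_n(K_t)$ have a local minimum in the interior of its domain?
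\end{problem}

A negative answer would complete the proof of \eqref{eq_conjecture} in the plane. In the flat floor model with $d\geq3$, indecomposable concave functions are plentiful, so Theorem \ref{thm_floor} does not decide whether cones minimize $q_n$ for $n\geq3$. Finally, Corollary \ref{cor_moments} suggests the question whether the number of vertices of a random polytope is even stochastically largest for ellipsoids.

\end{document}
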